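# Non-vanishing of almost all twisted central values for Siegel cusp forms and odd orthogonal groups of general rank: the level aspect

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ run over cusp forms on $\mathrm{SO}(2n+1)$ of a fixed sufficiently large weight and of odd square free principal level $N$. Let $q$ run over primes of size a small power of $N$. We prove that, outside a set of pairs $(F,q)$ of density $O(N^{-\eta})$, the degree $2n$ central value $L(\frac12,F\otimes\chi)$ is non-zero for every character $\chi$ modulo $q$ of order at least $q^{1-\eta}$. Hence 100% of these central values are non-zero in every degree, and the average order of vanishing tends to zero. Neither GRH nor ordinarity is assumed. The case $n=2$ concerns spinor $L$-functions of holomorphic Siegel cusp forms.

## 1. Introduction

Let $G$ be a reductive group over $\mathbb Q$. A basic use of equidistribution theorems for families of automorphic representations of $G(\mathbb A)$ is the study of central zeros of their $L$-functions. One expects that almost no member of a family vanishes at the center unless its root number forces it to.

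Shin and Templier [ST] determined the low-lying zeros of very general families, for test functions of small support. Kim, Wakatsuki and Yamauchi [KWY] did this for holomorphic Siegel cusp forms. They deduced under GRH that the average order of vanishing at $s=\frac12$ is bounded, for standard $L$-functions and for spinor $L$-functions of $\mathrm{GSp}(4)$ [KWY, Section 10]. That argument gives no positive proportion of non-vanishing. For recent unconditional work in small degree, see [BD, WW].

For a fixed elliptic modular form, Rohrlich [Ro] and Chinta [Ch] proved the non-vanishing of almost all Dirichlet twists, of prime power and of prime conductor respectively, by averaging over Galois conjugates. See also [CN], and see [VO] for Galois averages in higher rank. On $\mathrm{GL}(2n)$, Dimitrov, Januszewski and Raghuram [DJR] treat twists of $p$-power conductor, assuming ordinarity at $p$. Without such an assumption, the existence of one non-vanishing twist is due to Luo [Lu] for $\mathrm{GL}(3)$ and to Radziwiłł and Yang [RY] for $\mathrm{GL}(4)$.

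In this paper we prove a theorem of Chinta's type in every even degree, for almost all members of a level aspect family. We first fix some notation.

Let $L$ be an even lattice of rank $2n+1$ and determinant $\pm2$, and put $G=\mathrm{SO}(L)$. We allow two cases:

- $L$ is split, with quadratic form $x_0^2+\sum_{i=1}^n x_ix_{-i}$;
- $L$ is positive definite. Such lattices exist when $n\equiv0,3 \pmod 4$.

Fix a discrete series representation $\sigma$ of $G(\mathbb R)$ and a $K_\infty$-finite unit vector $v\in\sigma$ such that

$$|\langle\sigma(g)v,v\rangle|\ll\|g\|^{-A},\qquad A=4n^2+1. \tag{1.1}$$

In the definite case every irreducible $\sigma$ qualifies, including the trivial one. In the split case (1.1) holds when the parameter of $\sigma$ is far enough from the walls [TV].

Let $HE(N)$ be an orthonormal Hecke eigenbasis of the cusp forms of type $(\sigma,v)$ and principal level $N$ (see Section 2). We call $F\in HE(N)$ *tempered* if its Arthur parameter is trivial on $\mathrm{SL}_2$, and write $HE(N)^t$ for the set of these forms. For such $F$ let $L(s,F)=\sum\lambda_F(m)m^{-s}$ be the standard $L$-function of degree $2n$. Let $\mathcal P(Q)$ be the set of primes $q\nmid N$ with $Q<q\le 2Q$.

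**Theorem 1.1.** *Fix $\delta>0$. There is $\eta=\eta(n,\delta)>0$ with the following property. Let $N$ be odd and square free, and let $N^{\delta}\le Q\le N^{\frac1{2n}-\delta}$. For all but a proportion $O(N^{-\eta})$ of the pairs $(F,q)\in HE(N)\times\mathcal P(Q)$, the form $F$ is tempered and*

$$L(\tfrac12,F\otimes\chi)\neq0\quad\text{for every character $\chi$ mod $q$ of order at least $q^{1-\eta}$.}$$

**Corollary 1.2.** *Under the same assumptions there is $\eta'>0$ such that*

$$\frac{1}{|HE(N)^t|\,|\mathcal P(Q)|}\sum_{F\in HE(N)^t}\ \sum_{q\in\mathcal P(Q)}\frac1{q-1}\sum_{\chi \bmod q}\operatorname{ord}_{s=\frac12}L(s,F\otimes\chi)\ll N^{-\eta'}.$$

*For the non-exceptional pairs of Theorem 1.1, the $L$-function $\prod_{\chi \bmod q}L(s,F\otimes\chi)$ of $F$ over $\mathbb Q(\mu_q)$ vanishes at $s=\frac12$ to order $O(q^{1-\eta/2})$.*

For $n=2$ and $L$ split we have $G=\mathrm{PGSp}(4)$. The lowest $K_\infty$-type coefficients of the holomorphic discrete series of weight $(k_1,k_2)$ are $O(\|g\|^{-k_2})$. So both statements apply to the spinor $L$-functions of Siegel cusp forms of degree two, trivial central character and weight $k_1\ge k_2\ge17$ with $k_1\equiv k_2 \pmod 2$. Scalar weights are included.

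The analytic input is an orthogonality relation for Dirichlet polynomials longer than the square root of the conductor. That square root is at most $N^n$. Write $m=m_1m_2$, where $m_1$ is the product of the primes $p\nmid 2N$ dividing $m$ exactly once, and put $\varrho(m)=m_1^{-1}m_2^{-1/2}$. Each $m_2$ is a squarefull number times a divisor of $2N$. Hence for $X\le N^{n+1}$,

$$\sum_{m_2\le X}m_2^{-1/2}\ll N^\varepsilon,\qquad \sum_{m\le X}\varrho(m)\ll N^\varepsilon. \tag{1.2}$$

**Theorem 1.3.** *Fix $0<\theta<\frac12$. Let $N$ be odd and square free, and put $X=N^{n+\frac12-\theta}$. There are $\eta_0=\eta_0(n,\theta)>0$ and a set $HE(N)^*\subset HE(N)^t$, containing all but a proportion $O(N^{-\eta_0})$ of $HE(N)$, such that for all complex numbers $|c(m)|\le1$,*

$$\frac1{|HE(N)|}\sum_{F\in HE(N)^*}\Big|\sum_{m\le X}\frac{c(m)\lambda_F(m)}{\sqrt m}\Big|^2\ll N^\varepsilon\sum_{m\le X}\varrho(m)|c(m)|^2+N^{-\theta}.$$

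We now compare the method with the earlier ones. In [ST] and [KWY] the Hecke operators are so small relative to $N$ that only unipotent classes contribute. Theorem 1.3 lies far outside that range. The proofs have three main steps.

1. We count all rational isometries of bounded height that are congruent to $1$ modulo $N$ (Theorem 3.1). The bound is of the kind predicted by Sarnak and Xue [SX]; see [AB] for $\mathrm{SL}_n(\mathbb Z)$. We prove it with Wall's parametrization of isometries [Wa].
2. This count controls $\lambda_F(m)\lambda_F(m')$ only when $\gcd(m,m')$ is small. We remove large common factors by a recursion on the spectral side, using the Ramanujan bound. Before that, we annihilate the non-tempered forms with one fixed Hecke operator, in the spirit of [LV].
3. We average over Galois conjugates of $\chi$, following [Ro, Ch]. Here the Hecke field varies with $F$, and its degree may be much larger than $q$. We show that it still meets $\mathbb Q(\mu_{q-1})$ in a small field for most $q$.

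The twist is essential in the third step. We do not obtain density one for the untwisted self-dual family. Nor do we treat the degree $2n+1$ standard $L$-functions of [KWY], whose central point is not critical. As in [KWY], we use Arthur's classification [Ar].

Section 2 sets up the notation. Section 3 contains the counting theorem and the resulting asymptotics of Hecke eigenvalues. Section 4 collects what we need from Arthur's classification. Theorem 1.3 is proved in Section 5, and the non-vanishing results in Sections 6 and 7.

## 2. Preliminaries

Throughout, $N$ is odd, square free and large. Implied constants may depend on $L,\sigma,v,\delta,\theta,\varepsilon$. The letter $C$ denotes a constant depending only on $L$, which may change from line to line. We write $\tau$ for the divisor function and $\varphi$ for Euler's function.

Let $V=L\otimes\mathbb Q$, with bilinear form $\langle\,,\rangle$. Fix a Euclidean norm on $V_{\mathbb R}$, and let $\|g\|$ be the operator norm. Then $\|g^{-1}\|\asymp\|g\|\ge1$ on $G(\mathbb R)$. The ball $\|g\|\le R$ has volume $O(R^{n^2})$, so $\|g\|^{-A}$ is integrable.

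For every prime $p$ the group $G$ is split over $\mathbb Q_p$, and the stabilizer $K_p$ of $L_p$ is hyperspecial. Put

$$K=\prod_pK_p,\qquad K_p(N)=\{g\in K_p:(g-1)L_p\subset NL_p\},\qquad K(N)=\prod_pK_p(N).$$

Normalize measures so that $K$ and $G(\mathbb Q)\backslash G(\mathbb A)$ have volume $1$. The *height* of $g\in G(\mathbb A_f)$ is

$$H(g)=[L:L\cap g^{-1}L].$$

It is bi-$K$-invariant, and $H(gg')$ divides $H(g)H(g')$.

Let $S(N)$ be the space of vectors $T(v)$, where $T$ runs over the $G(\mathbb R)$-maps from $\sigma$ to $L^2(G(\mathbb Q)\backslash G(\mathbb A))^{K(N)}$. It is finite dimensional, and consists of cusp forms by [Wl]. We choose an orthonormal basis $HE(N)$ such that each $F\in HE(N)$ lies in an irreducible cuspidal representation $\pi_F$.

Let $\mathcal H^N$ be the spherical Hecke algebra at the primes not dividing $N$. Write $\widehat h(F)$ for the eigenvalue of $h\in\mathcal H^N$ on $F$. We extend $h$ to a function $h_N$ on $G(\mathbb A_f)$ by the characteristic functions of $K_p(N)$ for $p\mid N$.

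Let $d_\sigma$ be the formal degree, and put

$$f_\sigma(g)=\overline{\langle\sigma(g)v,v\rangle},\qquad D_N=d_\sigma[K:K(N)].$$

By (1.1), $f_\sigma$ is integrable. By Schur orthogonality, $d_\sigma f_\sigma$ acts on the $K(N)$-fixed vectors of $L^2$ as the orthogonal projection onto $S(N)$. Comparing kernels gives

$$\sum_{F\in HE(N)}\widehat h(F)|F(x)|^2=D_N\sum_{\gamma\in G(\mathbb Q)}f_\sigma(x_\infty^{-1}\gamma x_\infty)\,h_N(x_f^{-1}\gamma x_f). \tag{2.1}$$

The right side converges absolutely and locally uniformly.

For $p\nmid2N$, let $t_p$ be $p^{-(n-1/2)}$ times the characteristic function of $K_p\,\mathrm{diag}(p,1,\dots,1,p^{-1})K_p$. This double coset has height $p$ and volume $(p^{2n}-1)/(p-1)$. It is minuscule, so $\widehat{t_p}(F)$ is the trace $\lambda_F(p)$ of the Satake parameter in $\mathrm{Sp}(2n,\mathbb C)$. For square free $m$ prime to $2N$ put $t_m=\prod_{p\mid m}t_p$. Then $\widehat{t_m}(F)=\lambda_F(m)\in\mathbb R$.

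## 3. Asymptotics of Hecke eigenvalues in a long range

**Theorem 3.1.** *Let $P,R\ge1$. The number of $\gamma\in G(\mathbb Q)$ with $\gamma\ne1$, $H(\gamma)\le P$, $\|\gamma\|\le R$ and $\gamma\in K_p(N)$ for all $p\mid N$ is*

$$\ll R^{4n^2}P^{n}\sum_{j=1}^n\Big(\frac{P}{N^{2n+1}}\Big)^j.$$

For a rational alternating form $\omega$ on a lattice $\Lambda$ put

$$\operatorname{den}(\omega)=[\Lambda:\{u\in\Lambda:\omega(\Lambda,u)\subset\mathbb Z\}].$$

This depends only on $\omega$ modulo integral forms. For a bilinear form on a Euclidean space with singular values $s_1,\dots,s_r$, put $J(\omega)=\prod_i\max(1,s_i)$.

The next lemma is the classical convergence of the constant term of a Siegel Eisenstein series on $\mathrm{SO}(r,r)$. We include a proof.

**Lemma 3.2.** *Let $r=2j$ and $s>r-1$. Then*

$$\sum_{\omega\in \mathrm{Alt}_r(\mathbb Q)/\mathrm{Alt}_r(\mathbb Z)}\operatorname{den}(\omega)^{-s}<\infty,\qquad\int_{\mathrm{Alt}_r(\mathbb R)}J(\omega)^{-s}\,d\omega<\infty.$$

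*Proof.* The sum is an Euler product $\prod_pZ_r(p)$. Consider the non-integral $\omega\in\mathrm{Alt}_r(\mathbb Q_p)$ whose smallest valuation is $-a$ and is attained at a given position $(i,l)$. Modulo $\mathbb Z_p$ there are at most $p^{a(2r-3)}$ choices for rows $i$ and $l$. Fix representatives for them.

Elimination over $\mathbb Z_p$ splits $\omega$ into a $2\times2$ block and a form $\omega'$ of size $r-2$, and $\operatorname{den}(\omega)=p^{2a}\operatorname{den}(\omega')$. The class of $\omega'$ determines the remaining entries of $\omega$ modulo $\mathbb Z_p$. Hence

$$Z_r(p)\le1+r^2Z_{r-2}(p)\sum_{a\ge1}p^{a(2r-3-2s)},\qquad Z_0(p)=1.$$

Since $2r-3-2s<-1$, the product converges by induction on $r$.

The singular values of a real alternating matrix come in pairs $y_1,y_1,\dots,y_j,y_j$. Their density is a constant times

$$\prod_{i<l}(y_i^2-y_l^2)^2\le\prod_i\max(1,y_i)^{2r-4}.$$

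As $J=\prod_i\max(1,y_i)^2$, the integral converges. ∎

*Proof of Theorem 3.1.* Given $\gamma$, put $W=(\gamma-1)V$ and $r=\dim W$. Then $\ker(\gamma-1)=W^\perp$. Since $\det\gamma=(-1)^r$, we have $r=2j$ with $1\le j\le n$.

Let $W_{\mathbb Z}=W\cap L$, and let $D$ be its covolume. The form $\langle\,,\rangle$ identifies $L$ with a sublattice of index $2$ in its dual. So $W^\perp\cap L$ has covolume $\asymp D$.

Define two bilinear forms on $W$ by

$$b(w,(\gamma-1)y)=2\langle w,y\rangle,\qquad\omega(w,(\gamma-1)y)=\langle w,(\gamma+1)y\rangle\qquad(w\in W,\ y\in V).$$

Both are well defined. The form $b$ is non-degenerate, the form $\omega$ is alternating, and $\omega=b+\langle\,,\rangle|_W$. The pair $(W,\omega)$ determines $b$, and therefore $\gamma$.

Let $T:V/W^\perp\to W$ be the isomorphism induced by $\gamma-1$. The pairing of $W$ with $V/W^\perp$ and its inverse have norms bounded in terms of $L$. So $|\det b|\asymp|\det T|^{-1}$, and all singular values of $b$ are $\gg R^{-1}$. Since $\omega-b$ has bounded norm,

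$$J(\omega)\ll R^r|\det b|\ll R^r|\det T|^{-1}. \tag{3.1}$$

Let $U=L\cap\gamma^{-1}L$. It contains $W^\perp\cap L$ and has index $H(\gamma)$ in $L$. By the congruence condition, $W'=N^{-1}(\gamma-1)U$ is contained in $W_{\mathbb Z}$. Its covolume is $\asymp N^{-r}|\det T|\,H(\gamma)/D$. Moreover

$$N\omega(W_{\mathbb Z},W')=\langle W_{\mathbb Z},(\gamma+1)U\rangle\subset\mathbb Z.$$

Thus, computing denominators on $W_{\mathbb Z}$,

$$\operatorname{den}(N\omega)\le[W_{\mathbb Z}:W']\ll N^{-r}|\det T|\,P/D^2.$$

Together with (3.1) this gives

$$\operatorname{den}(N\omega)\,J(\omega)\le(D_0/D)^2,\qquad D_0=C\,(R^rP/N^r)^{1/2}. \tag{3.2}$$

In particular $D\le D_0$.

Fix $W$. The forms $\omega$ for which $N\omega$ lies in a given class modulo integral forms make up a translate of the lattice $N^{-1}\mathrm{Alt}(W_{\mathbb Z},\mathbb Z)$. This lattice has covolume $\asymp N^{-r(r-1)/2}D^{-(r-1)}$.

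Since $W_{\mathbb Z}$ is primitive in $L$, every integral alternating form on it extends to $L$. So the lattice is generated by vectors of bounded length, and it has a fundamental domain of bounded diameter. A bounded translation changes $J$ by a bounded factor. We may therefore compare the sum of $J^{-s}$ over each translate with the integral of $J^{-s}$.

Take $s=r-\frac12$. By Lemma 3.2, the number of $\omega$ satisfying (3.2) is at most

$$\sum_\omega\Big(\frac{(D_0/D)^2}{\operatorname{den}(N\omega)J(\omega)}\Big)^{s}\ll N^{r(r-1)/2}D^{r-1}\Big(\frac{D_0}D\Big)^{2r-1}=N^{r(r-1)/2}D_0^{2r-1}D^{-r}.$$

By Schmidt [Sc, Theorem 3], there are $O(x^{2n+1})$ rational subspaces $W$ of dimension $r$ with $D\le x$. Since $r<2n+1$, summing over $W$ gives

$$\ll N^{r(r-1)/2}D_0^{2n+r}\ll R^{2j(n+j)}P^{n+j}N^{-j(2n+1)}.$$

Summing over $j$ completes the proof. ∎

We shall integrate (2.1) over a compact set $\Omega$. Let $Y$ be a parameter with $Y\ge2$ and $Y^{2nA}\le N$. In the definite case put $\Omega=G(\mathbb Q)\backslash G(\mathbb A)$.

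In the split case choose a Siegel set $\mathfrak S\subset G(\mathbb R)$ with $G(\mathbb A)=G(\mathbb Q)\mathfrak SK$. Its elements are $x=uak$. Here $u$ lies in a fixed compact subset of the upper unipotent group, $a$ is a positive diagonal element with $\alpha(a)\gg1$ for all simple roots $\alpha$, and $k\in K_\infty$. Put $y(x)=\max_\alpha\alpha(a)$, so that $\|x\|\ll y(x)^n$. Let $\Omega$ be the image of $\{x\in\mathfrak S:y(x)\le Y\}K$.

In both cases set

$$w(F)=\int_\Omega|F(x)|^2dx\in[0,1].$$

**Proposition 3.3.** *Let $1\le P\le N^{2n+1}$. Suppose that $h\in\mathcal H^N$ is supported on $H(g)\le P$ and satisfies $|h(g)|\le H(g)^{-n}$. Then*

$$\frac1{D_N}\sum_{F\in HE(N)}w(F)\widehat h(F)=\operatorname{vol}(\Omega)\,h(1)+O\Big(\frac{Y^{2nA}P}{N^{2n+1}}\Big).$$

*Proof.* Integrate (2.1) over $\Omega$. The element $\gamma=1$ gives the main term.

Each point of $\Omega$ has a representative $x$ with $\|x_\infty\|\ll Y^n$ and with $x_fL$ in a fixed finite set of lattices in the genus of $L$. For such $x$ we have

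$$|f_\sigma(x_\infty^{-1}\gamma x_\infty)|\ll Y^{2nA}\|\gamma\|^{-A}.$$

Apply Theorem 3.1 to the lattice $x_fL$. The elements $\gamma\neq1$ with $\|\gamma\|\asymp R$ and height $\asymp P'\le P$ contribute $O(Y^{2nA}R^{-1}P'/N^{2n+1})$. Now sum over dyadic $R$ and $P'$. ∎

**Lemma 3.4.** *We have $|HE(N)|\asymp D_N$. The number of $F$ with $w(F)<\frac12$ is $O(D_N(\log N)^n/Y)$.*

*Proof.* Proposition 3.3 for the unit of $\mathcal H^N$ gives $\sum_Fw(F)\asymp D_N$. It therefore suffices to prove, in the split case, that

$$\sum_F(1-w(F))\ll\frac{|HE(N)|}N+\frac{D_N(\log N)^n}Y. \tag{3.3}$$

Put $\Gamma=G(\mathbb Q)\cap K$ and $\Gamma(N)=G(\mathbb Q)\cap K(N)$.

*Far in the cusp.* Let $\alpha$ be a simple root, and let $U_\alpha$ be the unipotent radical of the corresponding maximal parabolic subgroup. For $x=uak\in\mathfrak S$ and $Z\in\operatorname{Lie}U_\alpha(\mathbb R)$ we have

$$|\mathrm{Ad}(x^{-1})Z|\ll|Z|/\alpha(a). \tag{3.4}$$

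For $k_f\in K$, the function $u'\mapsto F(u'xk_f)$ has mean zero on $(\Gamma(N)\cap U_\alpha)\backslash U_\alpha(\mathbb R)$. This quotient has a fundamental domain inside $\exp\{|Z|\le N^C\}$. Subtract the mean from $F(xk_f)$, and use (3.4) and the Cauchy–Schwarz inequality. This gives

$$|F(xk_f)|^2\ll\frac{N^{C}}{\alpha(a)^2}\ \operatorname*{avg}_Z\int_0^1\sum_i|(X_iF)(\exp(tZ)xk_f)|^2dt,$$

where $(X_i)$ is a basis of $\operatorname{Lie}G(\mathbb R)$.

Each set $\exp(tZ)\mathfrak S$ is covered by $O(N^C)$ translates under $\Gamma$ of a fixed Siegel set. Also $\|X_iF\|=\|\sigma(X_i)v\|\ll1$. So the region $y(x)>Y_1$ carries mass $O(N^C/Y_1^2)$ for each $F$. Taking $Y_1$ to be a large fixed power of $N$ gives the first term of (3.3).

*The range $Y<y(x)\le Y_1$.* Let $\delta_B$ be the modulus character of the Borel subgroup. We claim that

$$\sum_{\gamma\in\Gamma}\|x^{-1}\gamma x\|^{-A}\ll\delta_B(a). \tag{3.5}$$

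Consider the points $x'=u'aa'k'$, with $u'$ and $a'$ in fixed compact neighborhoods of $1$ and $k'\in K_\infty$. They form a set of measure $\asymp\delta_B(a)^{-1}$ inside a fixed Siegel set, and $x^{-1}x'$ is bounded. So the left side of (3.5) is comparable to $\sum_\gamma\|x^{-1}\gamma x'\|^{-A}$. The integral of this sum over $x'\in\Gamma\backslash G(\mathbb R)$ equals $\int\|g\|^{-A}dg\ll1$. This proves (3.5).

Choose a simple root with $\alpha(a)>Y$, and let $u_\alpha$ be its integral one-parameter subgroup. The cosets $\Gamma(N)u_\alpha(l)$ with $1\le l\le Y$ are distinct. The elements $x^{-1}u_\alpha(l)x$ are bounded, by (3.4). Hence (2.1) and (3.5) give

$$\sum_F|F(xk_f)|^2\ll D_N\sum_{\gamma\in\Gamma(N)}\|x^{-1}\gamma x\|^{-A}\ll D_N\,\delta_B(a)/Y.$$

The Haar measure is $\delta_B(a)^{-1}du\,da\,dk$, and the relevant $a$ form a set of measure $O((\log N)^n)$. This gives the second term of (3.3). ∎

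## 4. Arthur classification of the family

We use [Ar, Theorem 1.5.2], and [Ta] in the definite case. The representation $\pi_F$ belongs to the packet of a parameter

$$\psi=\Pi_1[d_1]\boxplus\dots\boxplus\Pi_l[d_l]$$

of degree $2n$. Here $\Pi_i$ is a self-dual cuspidal representation of a general linear group, and it is symplectic if $d_i=1$. The form $F$ is tempered when all $d_i=1$.

We also use the compatibility of local packets with cuspidal support [Mo, Xu]. It says that at each prime $p$ the semisimple Weil group representation underlying $\psi_p$ is the one attached to the cuspidal support of $\pi_{F,p}$. In particular $\psi_p$ is unramified for $p\nmid N$, and it gives the Satake parameter $s_p(F)$.

**Proposition 4.1.** *Let $F$ be tempered, so that $L(s,F\otimes\chi)=\prod_iL(s,\Pi_i\otimes\chi)$.*

1. *Each $\Pi_i$ is regular algebraic, and $\lambda_F(m)\ll m^\varepsilon$ uniformly in $F$. The gamma factor of $L(s,F\otimes\chi)$ is $\prod_{j=1}^n\Gamma_{\mathbb C}(s+a_j)$, where the numbers $a_j\in\frac12+\mathbb Z_{\ge0}$ depend only on $\sigma$.*
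2. *The conductor $c_F$ of $L(s,F)$ divides $N^{2n}$.*
3. *There is a number field $E_F\subset\mathbb C$ of degree $O(N^C)$ such that, for all $\iota\in\operatorname{Aut}(\mathbb C/E_F)$ and all Dirichlet characters $\chi$,*
$$L(\tfrac12,F\otimes\chi)=0\ \Longrightarrow\ L(\tfrac12,F\otimes(\iota\circ\chi))=0.$$

*Proof.* (1) The infinitesimal character of $\psi_\infty$ is that of $\sigma$. It consists of $2n$ distinct half-integers $\pm a_j$. Each $\Pi_i$ has even degree, so it is regular algebraic. Clozel's purity lemma [Cl] then determines the gamma factor. Each $\Pi_i$ is tempered at every prime by [Ca], which gives the bound for $\lambda_F(m)$.

(2) Let $p\mid N$. Since $N$ is square free, $\pi_{F,p}$ has depth zero, and so does its cuspidal support. Depth zero supercuspidal representations of general linear groups have tame parameters. The same holds for classical groups when $p$ is odd [LS]. Hence $\psi_p$ is tame, and its conductor exponent is at most $2n$.

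(3) Let $E_F$ be the compositum of the rationality fields of the $\Pi_i$. By [Cl, Théorème 3.13], the conjugates of $\Pi_i$ are cuspidal and cohomological, with the same weight and conductor. They all occur in the cohomology of level $N^{2n}$ with one coefficient system, taken from a finite list depending on $\sigma$. That cohomology has dimension $O(N^C)$, which bounds the degree.

If $L(\frac12,F\otimes\chi)=0$, then $L(\frac12,\Pi_i\otimes\chi)=0$ for some $i$. The representation $\Pi_i$ is symplectic, so it has a Shalika model, and the point $\frac12$ is critical. By Grobner and Raghuram [GR, Theorem 7.1.2] (see also [JST]), the quotient of $L(\frac12,\Pi_i\otimes\chi)$ by a non-zero period and a power of a Gauss sum is $\operatorname{Aut}(\mathbb C)$-equivariant in $(\Pi_i,\chi)$. Since $\iota$ fixes $\Pi_i$, the claim follows. ∎

For $p\nmid N$ let $r_p$ be the spherical Hecke function with Satake transform

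$$\widehat{r_p}(s)=\prod_\beta\big(1-p^{-1}\beta(s)\big),$$

where $\beta$ runs over all $2n^2$ roots of $\mathrm{Sp}(2n,\mathbb C)$. If some $d_i>1$, then two eigenvalues of $s_p(F)$ have ratio $p$. Hence

$$\begin{cases}\widehat{r_p}(F)=0&\text{if $F$ is not tempered},\\ (1-p^{-1})^{2n^2}\le\widehat{r_p}(F)\le(1+p^{-1})^{2n^2}&\text{if $F$ is tempered}.\end{cases} \tag{4.1}$$

The second line holds on the whole tempered spherical dual. By Plancherel inversion, $|r_p|\ll1$ and $r_p(1)=1+O(1/p)$. By the triangularity of the Satake transform, $r_p$ is supported on $H(g)\le p^C$.

**Lemma 4.2.** *There is $\kappa_0=\kappa_0(n)>0$ such that $\sum_{F\notin HE(N)^t}w(F)\ll D_NN^{-\kappa_0}$.*

*Proof.* Take a prime $p\nmid N$ with $p\asymp N^{\kappa_0}$. Apply Proposition 3.3 to the unit, and to $r_p$ divided by a suitable fixed power of $p$. If $\kappa_0$ is small, we find that both $\sum_Fw(F)$ and $\sum_Fw(F)\widehat{r_p}(F)$ equal $D_N(\operatorname{vol}\Omega+O(1/p))$. By (4.1) the second sum is $(1+O(1/p))\sum_{F\in HE(N)^t}w(F)$. Subtracting gives the claim. ∎

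## 5. Mean values of Dirichlet polynomials; proof of Theorem 1.3

Take $Y=N^\kappa$, where $\kappa(2nA+2n+2)=\theta/2$, and put

$$HE(N)^*=\{F\in HE(N)^t:w(F)\ge\tfrac12\}.$$

By Lemmas 3.4 and 4.2, this set has the required density. Define

$$\nu(F)=D_N^{-1}\,w(F)\,\widehat{r_2}(F).$$

By (4.1), $\nu$ is non-negative and supported on tempered forms. On $HE(N)^*$ it satisfies $\nu(F)\gg|HE(N)|^{-1}$.

Call a sequence $b$ *admissible* if $|b|\le1$ and $b$ is supported on square free $m\le X$ prime to $2N$. Put

$$S_F(b)=\sum_m\frac{b(m)\lambda_F(m)}{\sqrt m},\qquad\mathcal M(b)=\sum_F\nu(F)|S_F(b)|^2,\qquad\mathcal N(b)=\sum_m\frac{|b(m)|^2}m.$$

**Proposition 5.1.** *For admissible $b$ we have $\mathcal M(b)\ll N^\varepsilon\big(\mathcal N(b)+N^{-3\theta/2}\big)$.*

*Proof.* Expand the square as a sum over pairs $m,m'$. Write $\mathcal M(b)=\mathcal M_{\le}+\mathcal M_>$ according as $\gcd(m,m')\le Y$ or not.

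*Small common factors.* We have $\mathcal M_\le=D_N^{-1}\sum_Fw(F)\widehat{r_2}(F)\widehat h(F)$, where

$$h=\sum_{\gcd(m,m')\le Y}\frac{b(m)\overline{b(m')}}{\sqrt{mm'}}\;t_m*t_{m'}.$$

Let $d=\gcd(m,m')$. On the support of $t_m*t_{m'}$ we have $mm'=eH(g)$ for some $e\mid d^2$. The double coset defining $t_p$ has volume at most $p^{2n}$. Therefore

$$\frac{(t_m*t_{m'})(g)}{\sqrt{mm'}}\le\frac{d^{2n}}{(mm')^{n}}\le Y^{2n}H(g)^{-n}.$$

For a given $g$, at most $O(Y^2N^\varepsilon)$ pairs $(m,m')$ contribute. So $r_2*h$ is supported on $H(g)\ll X^2$, and it is $O(N^\varepsilon Y^{2n+2}H(g)^{-n})$.

The value $(t_m*t_{m'})(1)$ vanishes unless $m=m'$, and then it is at most $m/\varphi(m)$. Proposition 3.3 now gives

$$\mathcal M_\le\ll N^\varepsilon\Big(\mathcal N(b)+\frac{Y^{2nA+2n+2}X^2}{N^{2n+1}}\Big)=N^\varepsilon\big(\mathcal N(b)+N^{-3\theta/2}\big). \tag{5.1}$$

*Large common factors.* Put $\xi(l)=\sum_{d\mid l,\ d>Y}\mu(l/d)$. Then $|\xi(l)|\le\tau(l)$, and $\xi(l)=0$ for $l\le Y$. By Möbius inversion, $\sum_{l\mid\gcd(m,m')}\xi(l)$ is the indicator function of $\gcd(m,m')>Y$.

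Let $b_l(m)=b(lm)$. This is again admissible, and it vanishes unless $(l,m)=1$. So

$$\mathcal M_>=\sum_{Y<l\le X}\frac{\xi(l)}l\sum_F\nu(F)\,\lambda_F(l)^2\,|S_F(b_l)|^2.$$

Since $\nu\ge0$ is supported on tempered forms, Proposition 4.1(1) gives

$$\mathcal M_>\ll N^\varepsilon\sum_{Y<l\le X}\frac{\mathcal M(b_l)}l. \tag{5.2}$$

*Recursion.* We prove the proposition for $b$ supported on $m\le Y^k$, by induction on $k$. For $k=1$ it is (5.1). For $k>1$, each $b_l$ in (5.2) is supported on $m\le Y^{k-1}$. Moreover

$$\sum_l\frac{\mathcal N(b_l)}l=\sum_m\frac{\tau(m)|b(m)|^2}m\ll N^\varepsilon\mathcal N(b),\qquad\sum_{l\le X}\frac1l\ll N^\varepsilon.$$

So (5.1) and (5.2) complete the induction step. We need only $k\le(n+1)/\kappa+1$, which is independent of $N$. Hence the total loss is $N^\varepsilon$. ∎

Now let $|c(m)|\le1$ be arbitrary. For each $m_2$ define an admissible sequence by $b^{(m_2)}(m_1)=c(m_1m_2)$, where $m_1\le X/m_2$ is square free and prime to $2Nm_2$. For tempered $F$, the Cauchy–Schwarz inequality, Proposition 4.1(1) and (1.2) give

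$$\Big|\sum_{m\le X}\frac{c(m)\lambda_F(m)}{\sqrt m}\Big|^2=\Big|\sum_{m_2}\frac{\lambda_F(m_2)}{\sqrt{m_2}}S_F(b^{(m_2)})\Big|^2\ll N^\varepsilon\sum_{m_2}\frac{|S_F(b^{(m_2)})|^2}{\sqrt{m_2}}.$$

Sum this against $\nu$, and apply Proposition 5.1 and (1.2). This proves Theorem 1.3. ∎

## 6. Hecke fields and Galois orbits of characters

For an odd prime $q$ and a divisor $f$ of $q-1$, put

$$G_f=\{a\in(\mathbb Z/(q-1)\mathbb Z)^\times:a\equiv1 \bmod f\}.$$

This group has order $\varphi(q-1)/\varphi(f)$. It acts on characters modulo $q$ by $\chi\mapsto\chi^a$, preserving order and parity.

**Lemma 6.1.** *Let $E\subset\mathbb C$ be a number field of degree $O(N^C)$. Let $2\le Q\le N$ and $B\ge1$. For all but $O(QB^{-1/3}N^\varepsilon)$ primes $q\in\mathcal P(Q)$, there is a divisor $f\le B$ of $q-1$ such that every $a\in G_f$ is induced on $\mu_{q-1}$ by an element of $\operatorname{Aut}(\mathbb C/E)$.*

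*Proof.* Put $E_q=E\cap\mathbb Q(\mu_{q-1})$. A strictly increasing chain of subfields of $E$ has length $O(\log N)$. So the compositum of all the $E_q$ is already generated by $O(\log N)$ of them. It therefore lies in $\mathbb Q(\mu_M)$ for an integer $M$ with $\log M\ll(\log N)^2$.

Take $f=\gcd(q-1,M)$. Then $E_q\subset\mathbb Q(\mu_f)$. So every $a\in G_f$ acts trivially on $E_q$, and extends to an element of $\operatorname{Aut}(\mathbb C/E)$. The number of $q$ with $f>B$ is at most

$$\sum_{f\mid M,\ f>B}\frac{2Q}f\le2QB^{-1/3}\prod_{p\mid M}(1-p^{-2/3})^{-1}.$$

The integer $M$ has $O((\log N)^2)$ prime factors. So the product is $\exp(O((\log N)^{2/3}))\ll N^\varepsilon$. ∎

Let $g(\chi)=\sum_{x\in\mathbb F_q^\times}\chi(x)e^{2\pi ix/q}$. For a $G_f$-orbit $\mathcal O$ and an integer $c$ prime to $q$, put

$$a_{\mathcal O}(m)=\frac1{|\mathcal O|}\sum_{\chi\in\mathcal O}\chi(m),\qquad b_{\mathcal O,c}(m)=\frac1{|\mathcal O|}\sum_{\chi\in\mathcal O}\chi(c)\overline\chi(m)\frac{g(\chi)^{2n}}{q^n}.$$

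Both have absolute value at most $1$, and both vanish if $q\mid m$.

**Lemma 6.2.** *Suppose the characters in $\mathcal O$ have order $(q-1)/k$. Let $m$ be prime to $q$, of multiplicative order $o_q(m)$ modulo $q$. Then*

$$a_{\mathcal O}(m)\ll q^\varepsilon\frac{kf}{o_q(m)},\qquad b_{\mathcal O,c}(m)\ll q^\varepsilon\frac{kf}{\sqrt q}.$$

*Proof.* Fix $\chi\in\mathcal O$. For any function $\Phi$ on the characters modulo $q$, Möbius inversion gives

$$\sum_{a\in G_f}\Phi(\chi^a)=\sum_{\substack{e\mid q-1\\(e,f)=1}}\mu(e)\,\frac{q-1}{ef}\ \operatorname*{avg}_{\chi'\in\mathcal C_e}\Phi(\chi').$$

Here $\mathcal C_e$ is a coset of the subgroup generated by $\chi^{ef}$, and this subgroup has index $I_e\le kef$. The average of $\chi'(z)$ over $\mathcal C_e$ vanishes unless $z^{I_e}=1$ in $\mathbb F_q^\times$.

First take $\Phi(\chi')=\chi'(m)$. Only those $e$ with $kef\ge o_q(m)$ contribute, and each contributes at most $(q-1)k/o_q(m)$.

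Next take $\Phi(\chi')=\chi'(cm^{-1})g(\chi')^{2n}q^{-n}$. We have

$$g(\chi')^{2n}=\sum_{z\in\mathbb F_q^\times}\chi'(z)\,\mathrm{Kl}(z),\qquad \mathrm{Kl}(z)=\sum_{x_1\cdots x_{2n}=z}e^{2\pi i(x_1+\dots+x_{2n})/q}.$$

Deligne's bound [De] is $|\mathrm{Kl}(z)|\le2n\,q^{n-1/2}$. Only $I_e$ values of $z$ survive the average over $\mathcal C_e$. So that average is at most $2nI_e/\sqrt q$ in absolute value, and each $e$ contributes at most $2n(q-1)k/\sqrt q$.

In both cases, sum over $e$ and divide by $|G_f|\gg q^{1-\varepsilon}/f$. ∎

## 7. The order of vanishing at $s=\frac12$; proofs of Theorem 1.1 and Corollary 1.2

*Proof of Theorem 1.1.* The range for $Q$ is empty unless $\delta\le1/(4n)$, so we assume this. Put

$$\theta=n\delta/2,\qquad X=N^{n+\frac12-\theta},\qquad B=N^{\delta/40}.$$

Let $\mathscr O_q$ be the collection of all $G_f$-orbits of characters modulo $q$ of order $(q-1)/k$, where $f$ and $k$ run over the divisors of $q-1$ up to $B$. The characters of a given order form at most $\varphi(f)$ orbits, so $|\mathscr O_q|\le B^3$. All these characters are primitive.

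We discard two sets of pairs $(F,q)$:

- those with $F\notin HE(N)^*$;
- those for which $q$ is exceptional in Lemma 6.1 with $E=E_F$.

Together they have proportion $O(N^{-\eta_0}+N^{\varepsilon-\delta/120})$.

Call a remaining pair *bad* if $L(\frac12,F\otimes\chi)=0$ for some $\chi$ modulo $q$ of order at least $(q-1)/B$. For a bad pair, Proposition 4.1(3) and Lemma 6.1 give an orbit $\mathcal O\in\mathscr O_q$ such that

$$L(\tfrac12,F\otimes\chi)=0\quad\text{for all }\chi\in\mathcal O. \tag{7.1}$$

The function $L(s,F\otimes\chi)$ is entire and has conductor $c_Fq^{2n}$. The $\Pi_i$ have trivial central character and are unramified at $q$. So the root number is $\pm\chi(c_F)g(\chi)^{2n}q^{-n}$, where the sign depends only on $F$ and $\chi(-1)$. The approximate functional equation [IK, Theorem 5.3] reads

$$L(\tfrac12,F\otimes\chi)=\sum_{m\ge1}\frac{\lambda_F(m)}{\sqrt m}\Big(\chi(m)\pm\chi(c_F)\overline\chi(m)\frac{g(\chi)^{2n}}{q^n}\Big)\mathcal V\Big(\frac m{\sqrt{c_F}\,q^n}\Big).$$

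The function $\mathcal V$ depends only on $\sigma$. It is bounded and rapidly decreasing, and $\mathcal V(y)=1+O(y^{1/2})$.

We have $\sqrt{c_F}\,q^n\ll N^{n+\frac12-n\delta}=XN^{-\theta}$. So the terms with $m>X$ contribute $O(1/N)$. Averaging over $\mathcal O$ gives

$$\frac1{|\mathcal O|}\sum_{\chi\in\mathcal O}L(\tfrac12,F\otimes\chi)=1+S_1(F,\mathcal O,c_F)\pm S_2(F,\mathcal O,c_F)+o(1), \tag{7.2}$$

uniformly as $N\to\infty$, where

$$S_1(F,\mathcal O,c)=\sum_{2\le m\le X}\frac{\lambda_F(m)\,a_{\mathcal O}(m)}{\sqrt m}\,\mathcal V\Big(\frac m{\sqrt c\,q^n}\Big),$$

$$S_2(F,\mathcal O,c)=\sum_{m\le X}\frac{\lambda_F(m)\,b_{\mathcal O,c}(m)}{\sqrt m}\,\mathcal V\Big(\frac m{\sqrt c\,q^n}\Big).$$

By (7.1) and (7.2), a bad pair has $|S_1|^2+|S_2|^2\gg1$ for some $\mathcal O\in\mathscr O_q$ and some $c\mid N^{2n}$. So the number of bad pairs is

$$\ll\sum_{q\in\mathcal P(Q)}\ \sum_{\mathcal O\in\mathscr O_q}\ \sum_{c\mid N^{2n}}\ \sum_{F\in HE(N)^*}\big(|S_1(F,\mathcal O,c)|^2+|S_2(F,\mathcal O,c)|^2\big). \tag{7.3}$$

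The coefficients of $\lambda_F(m)$ no longer depend on $F$, so Theorem 1.3 applies to the innermost sum.

Let $\epsilon_q(m)=1$ if $q\nmid m$ and $o_q(m)\le Q^{2/5}$, and let $\epsilon_q(m)=0$ otherwise. By Lemma 6.2, for all $\mathcal O\in\mathscr O_q$,

$$|a_{\mathcal O}(m)|^2\ll\epsilon_q(m)+N^\varepsilon B^4Q^{-4/5},\qquad|b_{\mathcal O,c}(m)|^2\ll N^\varepsilon B^4Q^{-1}.$$

Let $2\le m\le X$. Every $q$ with $\epsilon_q(m)=1$ divides the non-zero integer $\prod_{o\le Q^{2/5}}(m^o-1)$. Hence

$$\sum_q\epsilon_q(m)\ll Q^{4/5}\log N.$$

We also have $\tau(N^{2n})\ll N^\varepsilon$ and $|\mathcal P(Q)|\gg Q/\log Q$. Using these bounds and (1.2), we find that (7.3) is

$$\ll|HE(N)|\,|\mathcal P(Q)|\,N^\varepsilon B^7\big(Q^{-1/5}+N^{-\theta}\big)\ll|HE(N)|\,|\mathcal P(Q)|\,N^{\varepsilon-\delta/40}.$$

Take $\eta=\min(\eta_0,\delta/200)$. Since $q\le N$, we have $q^{1-\eta}\ge(q-1)/B$. This proves Theorem 1.1. ∎

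*Proof of Corollary 1.2.* Let $F$ be tempered. The standard bound for the number of zeros in a unit disc [IK, Proposition 5.7] gives

$$\operatorname{ord}_{s=\frac12}L(s,F\otimes\chi)\ll\log N$$

for every $\chi$ modulo $q$. At most $\tau(q-1)q^{1-\eta}$ characters have order less than $q^{1-\eta}$. So for a non-exceptional pair,

$$\sum_{\chi \bmod q}\operatorname{ord}_{s=\frac12}L(s,F\otimes\chi)\ll\tau(q-1)\,q^{1-\eta}\log N\ll q^{1-\eta/2}.$$

The exceptional pairs contribute $O(N^{-\eta}\log N)$ to the average. Since $q>N^\delta$, we may take $\eta'=\delta\eta/2$. ∎

**Remark 7.1.** The assumption that $N$ is square free enters only through Proposition 4.1(2). The results hold for any set of odd levels for which $c_F\mid N^{2n}$ is known. The average over $q$ is needed in Lemma 6.1. For one given $q$, we cannot exclude that most Hecke fields contain $\mathbb Q(\mu_{q-1})^+$.
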